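\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, tikz}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}
\newtheorem{defin}[thm]{Definition}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\one{{\bf 1}}

\begin{document}

\title{On the complexity of unknotting an alternating knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that it is NP-hard to compute the unknotting number of a prime alternating knot from an alternating diagram, and even to decide whether it equals the signature bound. The same holds for the four-dimensional clasp number, and for the slice genus of connected sums of two-strand torus knots. The argument extends, from one crossing change to arbitrarily many, Greene's method of reading an unknotting crossing off a lattice embedding supplied by Donaldson's theorem.
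\end{abstract}

\maketitle

\section{Introduction.}

Let $u(K)$ denote the unknotting number of a knot $K \subset S^3$. Let $c_4(K)$ denote the least number of double points of a generically immersed smooth disk in $B^4$ bounded by $K$, and $g_4(K)$ the smooth slice genus. All three are bounded below in terms of the signature \cite{Msig,OStrle}:
\begin{equation}\label{e: chain}
u(K) \geq c_4(K) \geq g_4(K) \geq |\sigma(K)|/2.
\end{equation}

Many invariants that are hard to determine in general become easy for alternating knots. A reduced alternating diagram displays the crossing number and the genus, and it shows whether the knot is prime or hyperbolic. Lackenby asks whether the unknotting number can also be detected, or at least estimated, from an alternating diagram \cite{Lack}. We address the following form of the detection problem.

\begin{q}\label{q: main}
Is there an efficient procedure that determines $u(K)$ from an alternating diagram of $K$? Is there at least one that decides whether $u(K) = |\sigma(K)|/2$?
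\end{q}

Two results point toward a positive answer. First, Greene developed a lattice obstruction to unknotting number one, and used it to locate an unknotting crossing for alternating 3-braid knots \cite{Greene}. McCoy extended this to all alternating knots \cite{McCoy}, which together with Tsukamoto's theorem \cite{T} gives a quick test for $u(K)=1$. Second, McCoy and Park recently proved that a {\em special} alternating knot has $u(K) = |\sigma(K)|/2$ exactly when it can be unknotted by that many changes in an alternating diagram \cite{MP}. Their proof places the changes in clasps, so this test is quick too.

In the other direction, the unlinking number of links is NP-hard, by work of de Mesmay, Rieck, Sedgwick and Tancer \cite{dMRST} and of Koenig and Tsvietkova \cite{KT}. The paper \cite{dMRST} also treats the clasp number and the four-ball Euler characteristic. These reductions use links with many components, and they make no restriction to alternating diagrams.

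Our main result answers both parts of Question \ref{q: main} in the negative, unless $\mathrm{P}=\mathrm{NP}$.

\begin{thm}\label{thm: main}
There is a polynomial-time algorithm that converts a Boolean formula $\Phi$ into a reduced alternating diagram $D$ of a prime knot $K$ with the following properties, where $m = |\sigma(K)|/2$.
\begin{enumerate}
\item If $\Phi$ is satisfiable, then changing some $m$ crossings of $D$ gives the unknot.
\item If $\Phi$ is not satisfiable, then $c_4(K) > m$.
\end{enumerate}
\end{thm}

The slicing number and the concordance unknotting number lie between $c_4$ and $u$ \cite{OStrle}, and unknot recognition is in NP \cite{HLP}. The next statement therefore follows at once.

\begin{cor}
Given an alternating diagram of a prime knot $K$, it is NP-hard to decide whether $u(K) = |\sigma(K)|/2$. The same is true of the clasp number, the slicing number and the concordance unknotting number. It is NP-complete to decide whether an alternating knot diagram can be unknotted by changing at most a given number of its own crossings.
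\end{cor}

The same method applies to the slice genus, where far simpler alternating knots suffice. The slice genus of sums of torus knots was studied by Livingston and Van Cott \cite{LVC}.

\begin{thm}\label{thm: genus}
Let $K$ be a connected sum of torus knots $T(2,\ell)$, with both signs of $\ell$ allowed, presented by an alternating diagram. It is NP-hard to decide whether $g_4(K) = |\sigma(K)|/2$.
\end{thm}

\subsection{Methodology.}
In \cite{Greene}, the double branched cover $\Sigma(K)$ is filled on one side by a definite 4-manifold coming from the diagram, and on the other by one coming from the crossing change. Donaldson's theorem embeds the Goeritz lattice in $\Z^N$. Greene's idea is that equalities among the Heegaard Floer correction terms force prescribed characteristic vectors to have all entries $\pm1$. The embedding matrix is then rigid enough to display the crossing.

We use the case of this principle that persists for any number of crossing changes. The correction term of the spin structure on $\Sigma(K)$ is $-\sigma(K)/4$ \cite{MOw}, and the second filling attains it when $c_4(K) = |\sigma(K)|/2$. As in \cite[Section 5]{Greene}, the resulting $\pm1$ vector can be written down from the diagram, so Floer homology does not appear in the proof. As there, it forces a row of the matrix to consist of $0$'s and $1$'s, up to a controlled number of exceptions. The criterion we obtain, Theorem \ref{t: criterion}, combines that observation with the obstruction of Cochran--Lickorish, Owens--Strle and McCoy--Park \cite{CL,OStrle,MP}.

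The new work lies in applying it. We construct alternating tangles that can be undone in two or three different ways, each of which uses up crossings shared with neighboring tangles. The competition for these crossings encodes a formula, in the manner of the constraint logic of Hearn and Demaine \cite{HD}. We then prove that every matrix allowed by the criterion records one of the intended ways of undoing each tangle. For a single crossing change, the correction terms show that a certain square submatrix is unimodular \cite{Greene}. Here we get the corresponding information by counting columns and estimating the length of the $\pm1$ vector.

\subsection{Organization.}
Section \ref{s: background} reviews white graphs and a move on them. Section \ref{s: criterion} proves the criterion and draws some general consequences. Section \ref{s: genus} gives the short proof of Theorem \ref{thm: genus}. Section \ref{s: construction} builds the diagram $D$ and proves the first part of Theorem \ref{thm: main}, and Section \ref{s: matrix} proves the second. Section \ref{s: conc} lists some questions that remain open.

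\section{White graphs and the Goeritz form.}\label{s: background}

\subsection{The signature.}
A connected graph in $S^2$ with edges signed $\pm$ is the white graph of a link diagram. Its vertices are the white regions and its edges are the crossings. Changing a crossing reverses a sign, and the diagram is alternating when all signs are $+$.

Let $\Gamma$ be such a graph with all signs $+$ and no loops. Write $V$ for its vertex set, $n = |V|-1$, and $\mu(u,v)$ for the number of edges between $u$ and $v$. The {\em Goeritz lattice} $\Lambda$ is the quotient of $\Z^V$ by the sum of all vertices, with the positive definite pairing
\[ \langle v,v \rangle = \deg v, \qquad \langle u,v \rangle = -\mu(u,v) \quad (u \ne v). \]
Suppose that $\Gamma$ represents a knot $K$, so that $\Lambda$ has odd determinant. Let $X$ be the double cover of $B^4$ branched along the pushed-in black surface. We fix the meaning of the sign $+$ so that $\Lambda$ is the intersection lattice of $X$, where $\partial X = \Sigma(K)$ \cite{GL}. Positive knots have negative signature.

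Given a partition $V = S \sqcup S'$ into two {\em sides}, call an edge a {\em cross edge} if it joins $S$ to $S'$, and a {\em side edge} otherwise. The partition is an {\em even splitting} if every vertex meets an even number of side edges. Write $N$ for the number of cross edges.

\begin{lem}\label{l: sig}
For an even splitting, the vector $w = \sum_{v \in S} v$ is characteristic in $\Lambda$. Moreover, $\langle w,w \rangle = N$ and $\sigma(K) = n-N$.
\end{lem}

\begin{proof}
Up to sign, $\langle w,v \rangle$ is the number of cross edges at $v$, and the sign is $+$ for $v\in S$. This gives the first two claims.

Orient $K$. Call a corner at a crossing {\em coherent} if one of its two arcs points in and the other points out. At each crossing, either the two white corners or the two black corners are coherent. The Gordon--Litherland formula \cite{GL} says that $\sigma(K)$ equals $n$ minus the number of crossings with coherent white corners. Every region has an even number of incoherent corners. Applied to the black regions, this shows that the crossings just counted are the cross edges of some partition of $V$. Applied to the white regions, it shows that this partition is an even splitting. Since the determinant is odd, characteristic vectors are unique modulo $2\Lambda$, so the partition is the given one.
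\end{proof}

\subsection{Blowing down.}
The second move below is a form of the untongue move of \cite{T,McCoy}.

\begin{lem}\label{l: moves}
The following operations on connected signed plane graphs preserve the double branched cover, provided that the graph stays connected.
\begin{enumerate}
\item Delete two edges that have the same ends and opposite signs.
\item Suppose that $a$ meets exactly three edges: positive ones to $b$ and $b'$, and a negative one to $x$. Delete $a$, add negative edges $bx$ and $b'x$, and add a positive edge $bb'$ if $b \ne b'$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the two crossings flank a tangle, possibly trivial, and can be removed by turning that tangle over. Deleting them is therefore a mutation, which preserves the double branched cover \cite{Viro}. Operation (2) is a third Reidemeister move. When $b=b'$ it is followed by the deletion of a loop. A loop is a nugatory crossing, and deleting it again changes the link by at most a mutation.
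\end{proof}

\section{A criterion for equality in the signature bound.}\label{s: criterion}

Throughout this section, $\Gamma$ represents an alternating knot $K$ and carries an even splitting with $m := (N-n)/2 \geq 0$. Thus $\sigma(K) = -2m$. We write $\one$ for a vector of all $1$'s.

\subsection{The embedding matrix.}

\begin{thm}\label{t: criterion}
If $g_4(K) = m$, then there is an integer matrix $A$ with $N$ columns and one row for each vertex, such that the following hold when each vertex is identified with its row.
\begin{enumerate}
\item $v \cdot v = \deg v$. For $u \ne v$, the product $u \cdot v$ is $-\mu(u,v)$ if $u$ and $v$ lie on the same side, and $+\mu(u,v)$ otherwise.
\item The rows in $S$ sum to $\one$, and so do the rows in $S'$.
\end{enumerate}
If $c_4(K) = m$, then $A$ can be chosen to contain $m$ disjoint pairs of equal columns.
\end{thm}

\begin{proof}
In both cases, $\Sigma(K)$ bounds a smooth negative definite 4-manifold $W$ with $b_2(W) = 2m$ and even intersection form.

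If $K$ bounds a surface $F \subset B^4$ of genus $m$, take the double cover branched along $F$. It has $b_2 = 2m$ and signature $\sigma(K)$ \cite{KTay}. Choose $f : B^4 \to \mathbb{C}$ with regular zero set $F$. Then $W = \{ z^2 = f \} \subset B^4 \times \mathbb{C}$ has trivial normal bundle, so it is spin.

If $c_4(K) = m$, then such a $W$ is provided by \cite[Theorem 1]{OStrle}, applied to the mirror of $K$; see also \cite[Proposition 5]{MP}. In this case $H_2(W)$ also contains $m$ pairwise orthogonal classes of square $-2$.

The closed manifold $X \cup -W$ is positive definite with $b_2 = n+2m = N$. By Donaldson's theorem \cite{D}, its intersection lattice is $\Z^N$. The images of $H_2(X)$ and $H_2(W)$ span a sublattice of odd index, since $H_1(\Sigma(K))$ has odd order. The vector $w$ of Lemma \ref{l: sig} is characteristic on this sublattice, and hence on $\Z^N$. So its $N$ entries are odd. Its norm is $N$, so after changing signs of basis vectors we have $w = \one$. For the row of $v$, take the image of $v$ if $v \in S$, and the image of $-v$ if $v \in S'$. This gives (1) and (2).

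A vector of norm $2$ orthogonal to $\one$ is a difference of two basis vectors, and two orthogonal vectors of this kind have disjoint supports. The $m$ classes from $W$ are orthogonal to every row, so they give the pairs of equal columns.
\end{proof}

\subsection{Rows and columns.}
Fix a matrix $A$ satisfying (1) and (2). The entries of a row $v$ sum to the number of cross edges at $v$. Hence $\sum_j v_j(v_j-1)$ is the number of side edges at $v$. We obtain the following, just as in \cite[Section 5]{Greene}.

\begin{lem}\label{l: rows}
If $v$ meets exactly two side edges, then one entry of $v$ is $-1$ or $2$, and all of the others are $0$ or $1$. \qed
\end{lem}

We call this one entry {\em exceptional}. A {\em string} is an induced path $v_1,\dots,v_{\ell-1}$, with $\ell \geq 3$, whose vertices have degree two and meet only side edges.

\begin{lem}\label{l: string}
For each string there are distinct basis vectors $\epsilon_0,\dots,\epsilon_{\ell-1}$ such that $v_i = \pm(\epsilon_{i-1} - \epsilon_i)$, with the same sign for all $i$. Call these $\ell$ columns its {\em block}. A row orthogonal to the string is constant on the block, and orthogonal strings have disjoint blocks.
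\end{lem}

\begin{proof}
Each $v_i$ has norm $2$ and sum $0$. Two such vectors with product $0$ have disjoint supports. Two with product $-1$ share one column, where they have opposite signs.
\end{proof}

A {\em cluster} is a component of the graph on $V$ formed by the side edges. We identify it with the sum of its rows. A cluster $C$ satisfies $C \cdot C = C \cdot \one$, so its entries are $0$ or $1$. By (2), each column then has a $1$ in exactly one cluster $C \subset S$ and exactly one cluster $C' \subset S'$. We call $(C,C')$ the {\em class} of the column, and also of any pair of vertices or edge with ends in $C$ and $C'$. A class contains $C \cdot C'$ columns, which is its number of edges. Let $\overline\Gamma$ be the simple bipartite graph whose vertices are the clusters and whose edges are the classes containing a column.

\begin{lem}\label{l: class}
Suppose that $\overline\Gamma$ has no cycle of length less than $6$, and that $v$ meets exactly two side edges. Then the entries of $v$ in any class sum to the number of edges at $v$ in that class. In particular, if $v$ has two $1$'s in a class, then it meets an edge of that class.
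\end{lem}

\begin{proof}
Label each edge of $\overline\Gamma$ by the first quantity minus the second. Computing $v \cdot C$ from (1) shows that the labels at each cluster $C$ sum to zero. If some label is non-zero, then, as $\overline\Gamma$ is bipartite, there is a cycle whose labels alternate in sign. It has at least three negative labels, and at least two of these lie on edges that avoid the cluster of $v$. Then $v$ has two negative entries, contrary to Lemma \ref{l: rows}. The last claim holds because such a class sum is at least $2-1$.
\end{proof}

\subsection{An example.}
The knot $6_2$ has a white graph with $S = \{a,b\}$, $S' = \{x\}$, $\mu(a,b) = 2$, $\mu(a,x) = 1$ and $\mu(b,x) = 3$. Here $m=1$, and we may take
\[ a = (-1,0,1,1), \qquad b = (2,1,0,0), \qquad x = (1,1,1,1). \]
The two equal columns single out the edge $ax$. Change it, and blow down $a$ by Lemma \ref{l: moves}(2). This creates two negative edges $bx$, which cancel two of the three positive ones and leave a tree. The first column, $2b-a+x$, records the blow-down. Note that the move uses up two edges which it does not change. Our construction makes different blow-downs compete for such edges.

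\section{Connected sums of torus knots.}\label{s: genus}

\begin{proof}[Proof of Theorem \ref{thm: genus}]
An instance of {\sc 3-Partition} consists of integers $B$ and $\ell_1,\dots,\ell_{3r}$ with $B/4 < \ell_i < B/2$ and $\sum \ell_i = rB$. It asks for a division of the $\ell_i$ into $r$ groups of sum $B$. Each such group has three members. The problem is NP-complete even when the numbers are written in unary \cite{GJ}. Replacing $\ell_i$ by $2\ell_i+1$ and $B$ by $2B+3$, we may assume that all of the numbers are odd and at least $3$.

Build $\Gamma$ from a vertex $o$ by attaching a cycle of length $\ell_i$ at $o$ for each $i$, and by adding vertices $u_1,\dots,u_r$, each joined to $o$ by $B$ edges. It represents
\[ K = \Big( \mathop{\#}_{j=1}^{r} T(2,B) \Big) \; \# \; \Big( \mathop{\#}_{i=1}^{3r} T(2,-\ell_i) \Big). \]
The set $S = \{u_1,\dots,u_r\}$ gives an even splitting with $N = rB$ and $n = rB-2r$, so $m=r$.

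If $B = \ell+\ell'+\ell''$, then two oriented saddle moves along one Seifert circle turn $T(2,B)$ into $T(2,\ell) \# T(2,\ell') \# T(2,\ell'')$. This cobordism has genus one. So a solution of the instance gives $g_4(K) \leq r$, and equality holds by (\ref{e: chain}).

Conversely, suppose that $g_4(K) = r$, and apply Theorem \ref{t: criterion}. Each $u_j$ is a cluster, so the supports of these rows divide the columns into $r$ sets of size $B$. The $i$-th cycle, with $o$ removed, is a string. By Lemma \ref{l: string}, its block of $\ell_i$ columns lies in one of these sets, and different blocks are disjoint. Since $\sum \ell_i = rB$, this solves the instance.
\end{proof}

\section{Alternating knots from formulas.}\label{s: construction}

Satisfiability is NP-complete for formulas with at most three literals per clause whose variable--clause incidence graph is planar \cite{Lich}. We may assume in addition that:
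\begin{itemize}
\item each clause has two or three literals;
\item the incidence graph is connected; and
\item for each variable, one literal occurs at most once and the other at most twice. We call these the {\em rare} and the {\em common} literal.
\end{itemize}
The reductions are standard. First eliminate unit clauses. Next, join components across common faces by clauses $\alpha \vee \beta \vee \omega$, with $\omega$ a new variable each time. Finally, replace each variable with $r \geq 3$ occurrences by copies $\alpha_1,\dots,\alpha_r$, in the cyclic order of the occurrences, and add the clauses $\neg \alpha_i \vee \alpha_{i+1}$ for $i \in \Z/r$. Fix a formula $\Phi$ of this kind.

\subsection{Wires and tiles.}
The graph $\Gamma$ is assembled from the two pieces in Figure \ref{f: pieces}.

A {\em wire} $W(p;s,t)$ is attached to three given vertices $p,s,t$. It consists of four new vertices forming a cycle $p\,a_1a_2a_3a_4$, and the six further edges
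\[ ps, \quad a_1s, \quad a_2s, \quad a_3t, \quad a_4t, \quad pt. \]
It can be drawn in a triangle with corners $p,s,t$. The edges $ps$ and $pt$ are added to any that are already present.

A {\em tile} consists of a cycle
\[ c\; f_3 f_2 f_1\; k\; b_1 b_2 b_3 b_4 b_5\; h\; g_1 g_2 g_3 \]
and three more vertices $x,y,z$. It has single edges from $y$ to $b_1,b_3,b_4,b_5$ and from $z$ to $b_1,b_2,b_3$, together with the multiple edges listed below. It is drawn in a quadrilateral with corners $x,k,y,h$, some of whose sides are designated as {\em ports}.
\[
\begin{array}{l|cccccccc|l}
\text{kind of tile} & kz & hz & cz & cx & kx & hx & ky & hy & \text{ports} \\ \hline
\text{3-clause} & 1 & 4 & 5 & 5 & 4 & 1 & 3 & 3 & kx,\ ky,\ hy \\
\text{2-clause} & 1 & 4 & 5 & 5 & 4 & 1 & 1 & 3 & kx,\ hy \\
\text{variable} & 1 & 4 & 5 & 5 & 4 & 1 & 3 & 1 & kx,\ ky,\ hx
\end{array}
\]
To each variable tile we add a wire $W(x;c,h)$, drawn in the face $x\,c\,g_3g_2g_1\,h$.

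\begin{figure}
\centering
\begin{tikzpicture}[scale=0.9, v/.style={circle,draw,fill=white,inner sep=0.5pt,minimum size=13pt,font=\scriptsize}]
\begin{scope}[shift={(-6.3,-1)}]
\node[v] (p) at (0,0) {$p$};
\node[v] (a1) at (-0.65,1.15) {$a_1$};
\node[v] (a2) at (-0.45,2.1) {$a_2$};
\node[v] (a3) at (0.45,2.1) {$a_3$};
\node[v] (a4) at (0.65,1.15) {$a_4$};
\node[v] (s) at (-2.3,1.8) {$s$};
\node[v] (t) at (2.3,1.8) {$t$};
\draw[very thick] (p)--(a1)--(a2)--(a3)--(a4)--(p);
\draw (p)--(s) (s)--(a1) (s)--(a2) (p)--(t) (t)--(a3) (t)--(a4);
\end{scope}
\node[v] (k) at (180:1.8) {$k$};
\node[v] (b1) at (150:1.8) {$b_1$};
\node[v] (b2) at (120:1.8) {$b_2$};
\node[v] (b3) at (90:1.8) {$b_3$};
\node[v] (b4) at (60:1.8) {$b_4$};
\node[v] (b5) at (30:1.8) {$b_5$};
\node[v] (h) at (0:1.8) {$h$};
\node[v] (g1) at (-22.5:1.8) {$g_1$};
\node[v] (g2) at (-45:1.8) {$g_2$};
\node[v] (g3) at (-67.5:1.8) {$g_3$};
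\node[v] (c) at (-90:1.8) {$c$};
\node[v] (f3) at (-112.5:1.8) {$f_3$};
\node[v] (f2) at (-135:1.8) {$f_2$};
\node[v] (f1) at (-157.5:1.8) {$f_1$};
\node[v] (z) at (0,0) {$z$};
\node[v] (y) at (0,3.1) {$y$};
\node[v] (x) at (0,-3) {$x$};
\draw[very thick] (k)--(b1)--(b2)--(b3)--(b4)--(b5)--(h)--(g1)--(g2)--(g3)--(c)--(f3)--(f2)--(f1)--(k);
\draw (z)--(b1) (z)--(b2) (z)--(b3) (y)--(b3) (y)--(b4);
\draw (y) to[bend right=30] (b1);
\draw (y) to[bend left=30] (b5);
\draw[dashed] (z)--(k) (z)--(h) (z)--(c) (x)--(c);
\draw[dashed] (y) .. controls (-2.2,3) and (-3,1.2) .. (k);
\draw[dashed] (y) .. controls (2.2,3) and (3,1.2) .. (h);
\draw[dashed] (x) .. controls (-2.2,-2.9) and (-3,-1.2) .. (k);
\draw[dashed] (x) .. controls (2.2,-2.9) and (3,-1.2) .. (h);
\end{tikzpicture}
\caption{A wire and a tile. Thick edges are side edges. Dashed edges have the tabulated multiplicities.}\label{f: pieces}
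\end{figure}

The cycle of a tile belongs to $S$, and $x,y,z$ belong to $S'$. In a wire, the $a_i$ lie on the side of $p$, and $s,t$ will always lie on the other side. The vertices $a_i$ and $b_i$ are {\em light}, the vertices $k$ and $h$ are {\em heavy}, and the strings $f_1f_2f_3$ and $g_1g_2g_3$ are the {\em tails} of $k$ and $h$. All of these are {\em inner} vertices, and they form a set $I$. Every other vertex is a {\em base} vertex.

\subsection{Assembly.}
Draw the incidence graph of $\Phi$ in $S^2$. Replace each vertex by a tile of the corresponding kind, and each edge by a band between two ports. Each port receives at most one band. At a variable, use $kx$ for the rare literal and $ky,hx$ for the common one. A tile meets at most three bands, so we can match their cyclic order by reflecting the tile if necessary.

Each port has one end in $S$ and one in $S'$. We want each long side of a band to have both ends in $S$ or both in $S'$. Where this fails, cut the band in two and insert a 2-clause tile, reflected if necessary, which we call a {\em relay}. Its free sides $ky$ and $hx$ each run from $S$ to $S'$, so the two new bands are as desired.

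In each band, place vertices $p_0,p_2,\dots,p_8 \in S$ along one long side and $p_1,p_3,\dots,p_7 \in S'$ along the other, so that $p_0p_1$ and $p_7p_8$ are the two ports. The {\em rungs} $p_ip_{i+1}$, for $1 \leq i \leq 6$, cut the band into seven triangles. Put two edges along each rung, and fill the triangles with the wires $W(p_i;p_{i-1},p_{i+1})$, for $1 \leq i \leq 7$.

Finally, we join the base vertices by a tree. The tiles and bands form a connected planar surface, whose boundary contains all base vertices except the $c$'s and $z$'s. Along each boundary component, join consecutive base vertices by arcs just outside the surface. Draw further arcs alongside each rung and each $cx$ and $cz$. These arcs connect all of the base vertices. Keep a spanning tree of them. Turn each arc of the tree into a path of $5$ or $6$ cross edges, as the sides of its ends require. We call these {\em tree edges}, and count the new vertices as base vertices.

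Let $\Gamma$ be the resulting plane graph and $D$ its alternating diagram. They can be built in polynomial time. The side edges are those of the cycles of the wires and tiles, so the splitting is even, and each inner vertex meets two side edges. Each cluster contains exactly one base vertex, and
\begin{equation}\label{e: n}
n = |I| + \#\{\text{tree edges}\}.
\end{equation}
A cycle in $\overline\Gamma$ must contain all six rungs of a band or one of the subdivided arcs. Hence Lemma \ref{l: class} applies to the inner vertices. The cross edges at the inner vertices of a tile lie in the classes of $cx$, $cy$ and $cz$. We call these the classes of the tile. Different tiles have no class in common.

Each tile and wire is 2-connected, adjacent pieces share two vertices, and the subdivided arcs have distinct ends. So $\Gamma$ is 2-connected, and $D$ is a reduced prime diagram.

\subsection{Schedules.}
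We now describe how to blow down the inner vertices. Divide those of a tile into its {\em arch} $b_1,\dots,b_5$ and its {\em frame}, which consists of $k$, $h$ and their tails. A {\em state} of a wire, arch or frame is one of the following orders for removing its vertices. The superscript on a vertex $a$ is its {\em target} $\tau(a)$.
\[
\begin{array}{ll|l|l}
 & \text{state} & \text{order and targets} & \text{demands} \\ \hline
\text{wire} & \text{toward } s & a_4^t\, a_2^s\, a_3^s\, a_1^s & ps:3,\ pt:1 \\
 & \text{toward } t & a_1^s\, a_3^t\, a_2^t\, a_4^t & ps:1,\ pt:3 \\ \hline
\text{arch} & 1 & b_2^z\, b_4^y\, b_1^y\, b_3^y\, b_5^y & ky:3,\ hy:1 \\
 & 2 & b_2^z\, b_5^y\, b_3^y\, b_4^y\, b_1^y & ky:1,\ hy:3 \\
 & 3 & b_4^y\, b_3^z\, b_5^z\, b_2^z\, b_1^y & ky:1,\ hy:1,\ hz:2 \\ \hline
\text{frame} & \mathrm{L} & k^z f_1^z f_2^z f_3^z\, h^x g_1^x g_2^x g_3^x & kz,hx:-1,\ hz:4,\ cz:1,\ cx:5 \\
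 & \mathrm{R} & h^x g_1^x g_2^x g_3^x\, k^z f_1^z f_2^z f_3^z & kz,hx:-1,\ kx:4,\ cx:1,\ cz:5
\end{array}
\]
A {\em schedule} is a choice of state for every wire, arch and frame. We remove all wires first, then all arches, then all frames. When $a$ is removed, its two current neighbors $b,b'$ on its cycle become adjacent, and we call $a$ a {\em child} of each. For the last inner vertex of a cycle, $b=b'$. Put
\[ \gamma_a = b+b'-a+\tau(a) \in \Z^V. \]
The {\em demand} on a pair of vertices $u,v$ from opposite sides is
\begin{equation}\label{e: demand}
\delta(u,v) = \sum_{a \in I} \gamma_a(u)\,\gamma_a(v).
\end{equation}

Running through each line of the table gives the following. If $u$ is light or lies in a tail, then $\delta(u,v) = \pm1$ when $uv$ is a cross edge, and $\delta(u,v)=0$ otherwise. The remaining contributions are those in the last column. For instance, a wire pointing toward $t$ has
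\begin{gather*}
\gamma_{a_1} = p+a_2-a_1+s, \qquad \gamma_{a_3} = a_2+a_4-a_3+t, \\
\gamma_{a_2} = p+a_4-a_2+t, \qquad \gamma_{a_4} = 2p-a_4+t.
\end{gather*}
Comparing with the multiplicities, we find that every schedule satisfies
\begin{equation}\label{e: parity}
\delta(u,v) \equiv \mu(u,v) \pmod 2 \quad \text{and} \quad \delta(u,v) \geq -1,
\end{equation}
unless $uv$ is a tree edge, in which case $\delta(u,v) = 0$.

\begin{defin}
A schedule is {\em feasible} if $\delta(u,v) \leq \mu(u,v)$ for all $u \in S$ and $v \in S'$.
\end{defin}

\begin{lem}\label{l: sat}
A feasible schedule exists if and only if $\Phi$ is satisfiable.
\end{lem}

\begin{proof}
Say that a wire {\em charges} the pair on which it places a demand of $3$. This exceeds the one edge supplied by the wire by $2$. From the two tables, feasibility amounts to the following conditions.
\begin{itemize}
\item A rung, or a pair $hx$, is charged at most once.
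\item If $kx$ is charged, the frame is in state L. If $cx$ is charged, it is in state R.
\item Arch state 1 requires $ky$ to be an uncharged port. State 2 requires $hy$ to be an uncharged port. State 3 requires frame state R.
\end{itemize}

A band has seven wires and six rungs, so it charges at least one of its ports. It can charge either one alone.

A clause tile cannot have all of its ports charged, since then no arch state is available. Any other pattern is allowed: use $(3,\mathrm{R})$, $(1,\mathrm{L})$ or $(2,\mathrm{L})$ if the port $kx$, $ky$ or $hy$, respectively, is uncharged. In particular, two bands joined by a relay behave like a single band.

Consider a variable tile. A charge on $kx$ forces states L and 1, and forces the added wire to charge $hx$. So the bands charge neither $ky$ nor $hx$, and this pattern is allowed. If $kx$ is uncharged, then states R and 3, with the added wire charging $cx$, let the bands charge both $ky$ and $hx$.

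Given a feasible schedule, every clause has an uncharged port, and the band there charges a variable tile. Declare the corresponding literal true. By the last paragraph, no two opposite literals are declared true, so $\Phi$ is satisfiable. Conversely, given a satisfying assignment, let each band charge only its variable if its literal is true, and only its clause otherwise.
\end{proof}

\begin{prop}\label{p: unknot}
The diagram $D$ represents a prime knot $K$. If a feasible schedule exists, then changing $m = (N-n)/2$ crossings of $D$ gives the unknot.
\end{prop}

\begin{proof}
Take a feasible schedule. Away from the tree edges, (\ref{e: parity}) allows us to change $(\mu(u,v) - \delta(u,v))/2$ of the edges between $u\in S$ and $v\in S'$, so that their signed count becomes $\delta(u,v)$. Each $a \in I$ contributes $1$ to the total demand. By (\ref{e: n}), the number of changes is therefore $(N-n)/2$.

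Remove the inner vertices in the scheduled order. We claim that at each stage the signed counts are given by (\ref{e: demand}), summed over the inner vertices that remain. When the turn of $a$ comes, $\gamma_a$ is the only remaining term that involves $a$. So the cross edges at $a$ cancel by Lemma \ref{l: moves}(1), except for one negative edge to $\tau(a)$. Now Lemma \ref{l: moves}(2) removes $a$ and subtracts its term from the counts, as claimed. The tree edges and side edges keep the graph connected throughout.

At the end, everything cancels except the tree, which represents the unknot. So the changed diagram has double branched cover $S^3$, and it represents the unknot by Waldhausen's theorem \cite{Wald}.

In general, any schedule becomes feasible after adding pairs of parallel edges alongside existing ones. Neither this nor a crossing change affects the number of components, so $D$ represents a knot. It is prime by Menasco's theorem \cite{Men}.
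\end{proof}

Every wire and tile has more cross edges than inner vertices, so $m>0$ by (\ref{e: n}). Thus $m = |\sigma(K)|/2$, and Lemma \ref{l: sat} and Proposition \ref{p: unknot} prove Theorem \ref{thm: main}(1).

\section{From embeddings to schedules.}\label{s: matrix}

Assume now that $c_4(K) = m$. Fix a matrix $A$ and $m$ pairs of equal columns as in Theorem \ref{t: criterion}. Call the other $n$ columns {\em single}. Exceptional entries of inner rows lie in single columns. We write $v(e)$ for the entry of the row $v$ in the column $e$. Our goal is the following statement.

\begin{prop}\label{p: columns}
There is a schedule such that the vectors $\gamma_a$, for $a \in I$, occur as distinct columns of $A$, and all other columns of $A$ are non-negative.
\end{prop}

We first account for all of the single columns. We then recover the states of the wires and arches from the light rows, and those of the frames from the heavy rows.

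\subsection{Counting columns.}
The entries of a light row $a$ sum to $1$ or $2$. If its exceptional entry were $2$, then all of the others would vanish, which is impossible because $a$ has product $-1$ with a neighbor. So $a$ has a $-1$ in some column $e(a)$, and two or three $1$'s.

No cross edge joins two light vertices, so distinct light rows have product at most $0$. Hence the columns $e(a)$ are distinct. Let $O$ be the set of them.

\begin{lem}\label{l: count}
The single columns are the disjoint union of $O$, the blocks of the tails, and one column for each tree edge. Inner rows vanish in the last kind of column, and light rows vanish on the blocks.
\end{lem}

\begin{proof}
A tree edge is alone in its class. So that class has one column, which must be single, and inner rows vanish there by Lemma \ref{l: class}. The blocks are disjoint by Lemma \ref{l: string}. Their columns are single, since a tail row has no repeated non-zero entry. A light row is constant on each block, and it has no four equal non-zero entries, so it vanishes there.

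We have found one single column for each light vertex, eight for each frame, and one for each tree edge. By (\ref{e: n}), these are all of them.
\end{proof}

\subsection{The light rows.}
Let $\bar a$ be the restriction of a light row $a$ to $O$, and call $q_a = \bar a \cdot \bar a$ its {\em weight}. Outside $O$, the row $a$ either vanishes or equals $1$ on exactly one pair of columns, which we call {\em the pair of $a$}. Accordingly $q_a$ is $\deg a$ or $\deg a-2$. In both cases,
\begin{equation}\label{e: sum}
\bar a \cdot \one = q_a - 2.
\end{equation}

The light vertices of a wire or an arch form a {\em chain}, with degrees $(3,3,3,3)$ or $(4,3,4,3,3)$. These have Gram determinants $55$ and $287$, and different chains are orthogonal. Deleting paired columns does not change products modulo $2$. So the vectors $\bar a$ are independent, and they form a basis of $\Q^O$.

Two light rows $a,a'$ cannot have the same pair. Otherwise $\bar a \cdot \bar a' \leq -2$ while both weights are at most $2$, which forces $\bar a = -\bar a'$. Thus $\bar a \cdot \bar a' = a \cdot a'$ for $a \ne a'$. So the restricted chains are still mutually orthogonal. Each has a positive definite tridiagonal Gram matrix $Q$, with the weights on the diagonal and $-1$ beside it. All entries of $Q^{-1}$ are positive, by the cofactor formula. No two consecutive weights equal $1$.

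\begin{lem}\label{l: 434}
The weights $q_1,\dots,q_5$ of an arch do not begin with $4,3,4$.
\end{lem}

\begin{proof}
Suppose that they do. Let $\zeta, \eta \in \Z^O$ be the indicator vectors of the classes of $cz$ and $cy$ for this tile. By Lemma \ref{l: class}, the pair of a light vertex lies in the class of one of its edges. The same lemma then shows that $\zeta$ is orthogonal to every other chain, and that
\[ (\zeta \cdot \bar b_i)_i = (1,1,1,0,0), \qquad (\eta \cdot \bar b_i)_i = (1,0,1,q_4-2,q_5-2). \]
Hence $\zeta = \sum \phi_i \bar b_i$ with $Q\phi = (1,1,1,0,0)^T$. All $\phi_i$ are positive, and the last two equations give $\phi_4 = q_5\phi_5$ and $\phi_3 = (q_4q_5-1)\phi_5$. Therefore
\[ 0 = \zeta \cdot \eta = \phi_1 + (2q_4q_5 - q_5 - 3)\,\phi_5. \]
The right side is positive for each of $(q_4,q_5) = (3,3), (3,1), (1,3)$, a contradiction.
\end{proof}

If $q_a = 1$, then $\bar a$ is minus the basis vector $e(a)$. So the neighbors of $a$ in its chain have a $1$ in this column, and all other light rows have a $0$. To {\em contract} $a$, delete its row and this column (compare \cite{Lisca,Greene}). Each neighbor loses $1$ from its weight, and if there are two, they become adjacent. The remaining rows still form a basis made up of orthogonal chains, and they still satisfy (\ref{e: sum}). The determinants of the chains do not change.

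\begin{lem}\label{l: unimodular}
Every chain has $\det Q = 1$.
\end{lem}

\begin{proof}
Contract until all remaining weights are at least $2$. We claim that the weights in each non-empty remaining chain have average at most $3$. This is clear for a wire, and for an arch with $q_1=q_3=2$. It is also clear for an arch with $q_2=1$, since contracting $b_2$ lowers $q_1$ and $q_3$. By Lemma \ref{l: 434}, any other arch begins with $2,3,4$ or $4,3,2$. The three choices of $(q_4,q_5)$ then leave
\[ (2,3,4,3,3),\ (2,3,4,2),\ (2,3,3,2) \quad \text{or} \quad (4,3,2,3,3),\ (4,3,2,2),\ (3). \]
This proves the claim.

Suppose that $r>0$ rows remain, and so $r$ columns. Write $\one = \sum \lambda_a \bar a$ in $\Q^r$. On each chain, (\ref{e: sum}) says that $Q\lambda = (q_a-2)_a$. So $Q(\one-\lambda) = (1,0,\dots,0,1)^T$, read as $(2)$ for a chain of length one. It follows that every $\lambda_a < 1$. Now
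\[ r = \one \cdot \one = \sum_a \lambda_a (q_a-2). \]
The sum is zero if all $q_a=2$. Otherwise it is strictly less than $\sum_a (q_a-2) \leq r$. Both are impossible, so every chain contracts completely.
\end{proof}

\begin{lem}\label{l: light}
There is a state for each wire and arch such that, for every light vertex $a$, the column $e(a)$ agrees with $\gamma_a$ in the light rows and lies in the class of $a\,\tau(a)$.
\end{lem}

\begin{proof}
Up to reversal, the possible weights of a wire are $(3,3,3,3)$, $(1,3,3,3)$, $(3,1,3,3)$, $(1,3,3,1)$ and $(1,3,1,3)$. Their determinants are $55,13,7,3,1$. For an arch, the determinants are as follows, where the columns give $q_1q_2q_3$ and the rows give $q_4q_5$.
\[
\begin{array}{c|rrrrrrr}
 & 212 & 214 & 412 & 414 & 232 & 234 & 432 \\ \hline
33 & -3 & 13 & 7 & 55 & 49 & 129 & 111 \\
31 & -1 & 3 & 1 & 13 & 11 & 31 & 25 \\
13 & -3 & 1 & -5 & 7 & 1 & 21 & 3
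\end{array}
\]
By Lemma \ref{l: unimodular}, the weights of a chain are therefore one of
\[ (3,1,3,1),\quad (1,3,1,3),\quad (2,1,4,1,3),\quad (4,1,2,3,1),\quad (2,3,2,1,3). \]
These contract in the orders given by the first five lines of the table of states, respectively. Choose the states accordingly. The description of contraction then gives the light entries of $e(a)$.

By Lemma \ref{l: class}, for each class $\kappa$ we have
\[ [\,e(a) \in \kappa\,] \equiv \#\{\text{edges at $a$ in } \kappa\} + \#\{\text{children $a'$ of } a : e(a') \in \kappa\} \pmod 2, \]
where the bracket is $1$ if the statement holds and $0$ otherwise. This determines the class of $e(a)$ by induction along the order of removal. By (\ref{e: parity}), the classes of the pairs $a\,\tau(a)$ obey the same recursion.
\end{proof}

\subsection{The heavy rows.}

\begin{lem}\label{l: heavy O}
Let $v$ be heavy and $a$ light. Then $v(e(a)) = \gamma_a(v)$. If $v$ is non-zero on the pair of $a$, then a cross edge joins $v$ to $a$.
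\end{lem}

\begin{proof}
Fix $v$. Let $\rho_a \in \{0,1\}$ be its value on the pair of $a$, with $\rho_a=0$ if $a$ has no pair. Let $\rho^0_a$ be $1$ if $a$ has both a pair and a cross edge to $v$, and $0$ otherwise. With sums taken over the children $a'$ of $a$, we have
\begin{align*}
v \cdot a &= -v(e(a)) + \sum v(e(a')) + 2\rho_a, \\
v \cdot a &= -\gamma_a(v) + \sum \gamma_{a'}(v) + 2\rho^0_a.
\end{align*}
The first line follows from Lemma \ref{l: light}. To check the second, suppose first that $v$ and $a$ lie on opposite sides. Then its first two terms add up to $\delta(a,v)$, which is $\mu(a,v) - 2\rho_a^0$ by the table of states. If they lie on the same side, the line says that $v$ is a neighbor of $a$ at its removal exactly when it was one at the start, or became one through the removal of a child.

Put $\Delta(a) = v(e(a)) - \gamma_a(v)$. Then
\begin{equation}\label{e: Delta}
\Delta(a) = \sum \Delta(a') + 2(\rho_a - \rho_a^0).
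\end{equation}
By induction, $\Delta$ is even. Since $\gamma_a(v) \in \{0,1\}$, a non-zero value $\Delta(a)$ makes $v(e(a))$ exceptional. So there is at most one such $a$. Suppose that there is one. Then $\rho_a \ne \rho_a^0$, so $a$ has a pair.

If $a$ lies in a wire, then it has weight $1$, and it is a child of a vertex of weight $3$. That vertex has no pair, so (\ref{e: Delta}) gives it the same non-zero value of $\Delta$. This is impossible.

If $a$ lies in an arch, then $\rho^0$ vanishes along the arch. So $\rho_a=1$ and $\Delta(a)=2$. By Lemma \ref{l: class}, $v$ belongs to the same tile as $a$. By (\ref{e: Delta}), $a$ is not a child of any light vertex, so it is the last vertex of the arch to be removed. But then $\gamma_a(v)=1$ and $v(e(a)) = 3$, contrary to Lemma \ref{l: rows}.

Hence $\Delta = 0$, and $\rho = \rho^0$ by (\ref{e: Delta}).
\end{proof}

\begin{lem}\label{l: frame}
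Each frame has a state for which the eight columns of its blocks can be labeled $e(a)$, for $a$ in the frame, so that $e(a)$ agrees with $\gamma_a$ in all inner rows and lies in the class of $a\,\tau(a)$. No paired column is non-zero in both heavy rows of a tile.
\end{lem}

\begin{proof}
A heavy row $v$ is constant on every block other than that of its own tail, so it is $0$ or $1$ there. By Lemmas \ref{l: count} and \ref{l: heavy O}, its exceptional entry must lie in its own block. Number that block as in Lemma \ref{l: string}. The row $v$ is orthogonal to the second and third vertices of its tail and has product $-1$ with the first. So on the block it is $(-1,0,0,0)$ or $(2,1,1,1)$.

Each block lies in one class, by Lemma \ref{l: class} applied to the tail. To find this class, apply the same lemma to $v$ modulo $2$. Its own block contributes an odd number, while other blocks and paired columns contribute even numbers. By Lemmas \ref{l: light} and \ref{l: heavy O}, the columns in $O$ contribute the demands that wires and arches place on the pairs containing $v$. In either state, the demands of the frame on such pairs are odd only on $kz$ and $hx$. So (\ref{e: parity}) places the block of $k$ in the class of $cz$, and the block of $h$ in the class of $cx$. By Lemma \ref{l: class}, the heavy rows of other tiles vanish on both blocks.

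We rule out $(2,1,1,1)$. In that case $v$ has no negative entry, and its block contributes $5$ to a class sum. For $v=k$, that class sum is $1$. For $v=h$ it is $1+3j$, where $j$ wires are attached along $hx$. Each of these wires has a vertex $a$ of weight $1$ that is adjacent to $h$ and has target $h$. By the proof of Lemma \ref{l: heavy O}, $h$ equals $1$ on $e(a)$ and on the pair of $a$. This contributes $3j$ more to the class sum. Both cases are impossible.

So each heavy row is $(-1,0,0,0)$ on its block, and the sign in Lemma \ref{l: string} is $+$. Label each column of the two blocks by the frame vertex that has a $-1$ in it. Let $\alpha$ be the value of $h$ on the block of $k$, and $\beta$ the value of $k$ on the block of $h$. Let $\nu$ be the number of pairs on which both rows are non-zero. In $O$, these rows overlap only in the column of the last vertex of the arch. Therefore
\[ 0 = k \cdot h = 1 - \alpha - \beta + 2\nu. \]
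It follows that $\nu=0$, and that $(\alpha,\beta)$ is $(1,0)$ or $(0,1)$. The inner entries are those of state L in the first case, and of state R in the second.
\end{proof}

\subsection{End of the proof.}

\begin{proof}[Proof of Proposition \ref{p: columns}]
The last three lemmas give a schedule, and a column $e(a)$ for each $a \in I$. This column agrees with $\gamma_a$ in all inner rows. It lies in the class of $a\,\tau(a)$, so it has the same sum as $\gamma_a$ over each cluster. A cluster has only one base vertex, so $e(a) = \gamma_a$.

By Lemma \ref{l: count}, any other column is paired or belongs to a tree edge. Its inner entries are $0$ or $1$. Each cluster has at most one inner row that is non-zero there. Indeed, tail rows vanish, light rows do not share pairs, and Lemmas \ref{l: heavy O} and \ref{l: frame} deal with the heavy rows. If an inner row is non-zero in the column, then its cluster has sum $1$ there, by Lemma \ref{l: class}. So the base entries are non-negative as well.
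\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}(2)]
By (\ref{e: chain}), we have $c_4(K) \geq m$. Suppose that equality holds, and take the schedule of Proposition \ref{p: columns}. For $u \in S$ and $v \in S'$,
\[ \mu(u,v) = u \cdot v \geq \sum_{a \in I} \gamma_a(u)\,\gamma_a(v) = \delta(u,v). \]
The schedule is therefore feasible, and $\Phi$ is satisfiable by Lemma \ref{l: sat}.
\end{proof}

\section{Conclusion.}\label{s: conc}

\subsection{Estimating the unknotting number.}
Theorem \ref{thm: main} separates $u(K)=m$ from $u(K) \geq m+1$. Once an extra crossing change is allowed, the filling $W$ may be indefinite, and Donaldson's theorem no longer applies. So we have not settled the part of Lackenby's question that concerns estimates. Nor do we know whether $u(K)$ is computable at all for alternating knots.

\begin{q}
Can the unknotting number of an alternating knot be approximated within a constant factor in polynomial time?
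\end{q}

\subsection{Bounded signature.}
In both of our reductions, $m$ grows with the size of the input. For $m=1$, McCoy's theorem makes the unknotting problem easy.

\begin{q}
For fixed $m \geq 2$, is there a polynomial-time algorithm that decides whether an alternating knot with $|\sigma(K)|=2m$ has $u(K)=m$?
\end{q}

A search through the crossings of the diagram does not suffice, as the Bleiler--Nakanishi example $10_8$ shows \cite{Bleiler}. A first step would be to extend the full correction term symmetry used in \cite{Greene} from one crossing change to several.

\begin{thebibliography}{99}

\bibitem{Bleiler} S. A. Bleiler. A note on unknotting number. {\em Math. Proc. Cambridge Philos. Soc.} 96 (1984) 469--471.

\bibitem{CL} T. D. Cochran and W. B. R. Lickorish. Unknotting information from 4-manifolds. {\em Trans. Amer. Math. Soc.} 297 (1986) 125--142.

\bibitem{dMRST} A. de Mesmay, Y. Rieck, E. Sedgwick and M. Tancer. The unbearable hardness of unknotting. {\em Adv. Math.} 381 (2021). {\tt arXiv:1810.03502}.

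\bibitem{D} S. K. Donaldson. The orientation of Yang--Mills moduli spaces and 4-manifold topology. {\em J. Diff. Geom.} 26 (1987) 397--428.

\bibitem{GJ} M. R. Garey and D. S. Johnson. {\em Computers and Intractability.} W. H. Freeman (1979).

\bibitem{GL} C. McA. Gordon and R. A. Litherland. On the signature of a link. {\em Invent. Math.} 47 (1978) 53--69.

\bibitem{Greene} J. Greene. On closed 3-braids with unknotting number one. {\tt arXiv:0902.1573} (2009).

\bibitem{HLP} J. Hass, J. C. Lagarias and N. Pippenger. The computational complexity of knot and link problems. {\em J. ACM} 46 (1999) 185--211.

\bibitem{HD} R. A. Hearn and E. D. Demaine. {\em Games, Puzzles, and Computation.} A K Peters (2009).

\bibitem{KTay} L. H. Kauffman and L. R. Taylor. Signature of links. {\em Trans. Amer. Math. Soc.} 216 (1976) 351--365.

\bibitem{KT} D. Koenig and A. Tsvietkova. NP-hard problems naturally arising in knot theory. {\em Trans. Amer. Math. Soc. Ser. B} 8 (2021). {\tt arXiv:1809.10334}.

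\bibitem{Lack} M. Lackenby. Elementary knot theory. In {\em Lectures on Geometry}, Oxford Univ. Press (2017) 29--64.

\bibitem{Lich} D. Lichtenstein. Planar formulae and their uses. {\em SIAM J. Comput.} 11 (1982) 329--343.

\bibitem{Lisca} P. Lisca. Lens spaces, rational balls and the ribbon conjecture. {\em Geom. Topol.} 11 (2007) 429--472.

\bibitem{LVC} C. Livingston and C. A. Van Cott. The four-genus of connected sums of torus knots. {\em Math. Proc. Cambridge Philos. Soc.} 164 (2018).

\bibitem{MOw} C. Manolescu and B. Owens. A concordance invariant from the Floer homology of double branched covers. {\em Int. Math. Res. Not.} (2007).

\bibitem{McCoy} D. McCoy. Alternating knots with unknotting number one. {\em Adv. Math.} 305 (2017) 757--802.

\bibitem{MP} D. McCoy and J. Park. Special alternating links of minimal unlinking number. {\tt arXiv:2603.10732} (2026).

\bibitem{Men} W. Menasco. Closed incompressible surfaces in alternating knot and link complements. {\em Topology} 23 (1984) 37--44.

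\bibitem{Msig} K. Murasugi. On a certain numerical invariant of link types. {\em Trans. Amer. Math. Soc.} 117 (1965) 387--422.

\bibitem{OStrle} B. Owens and S. Strle. Immersed disks, slicing numbers and concordance unknotting numbers. {\em Comm. Anal. Geom.} 24 (2016). {\tt arXiv:1311.6702}.

\bibitem{T} T. Tsukamoto. The almost alternating diagrams of the trivial knot. {\em J. Topol.} 2 (2009) 77--104.

\bibitem{Viro} O. Ya. Viro. Nonprojecting isotopies and knots with homeomorphic coverings. {\em J. Soviet Math.} 12 (1979) 86--96.

\bibitem{Wald} F. Waldhausen. \"Uber Involutionen der 3-Sph\"are. {\em Topology} 8 (1969) 81--91.

\end{thebibliography}

\end{document}
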